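# Smectic and columnar phases of hard particles in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider identical, parallel, rigid particles in $\mathbb R^3$ whose only interaction is that they cannot overlap. We construct a polyhedral particle for which this gas has a smectic phase: a Gibbs state that is periodic in one direction, invariant under all translations along the layers, and has decaying truncated correlations. A second particle has a columnar phase. Both phases also occur for explicit smooth, repulsive, finite-range pair potentials. The proof reduces the gas to a lattice model for the local phase of the density wave, and controls this model on all scales by a block-spin renormalization group. Dislocations and all other defects are allowed.

## 1. Introduction

Liquid crystals are classified by the symmetries that they break. A nematic keeps the full translation group. A smectic is a periodic stack of liquid layers, and a columnar phase is a two-dimensional lattice of liquid columns. Simulations indicate that excluded volume alone can produce layers and columns, even when all particles are held parallel [SLF86, VF91].

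Disertori, Giuliani and Jauslin [DGJ20] proved nematic order for hard plates in $\mathbb R^3$ with finitely many orientations. They list the smectic among the phases that had not been derived from any model of interacting particles in the three-dimensional continuum. The difficulty is of a different kind from the one they overcame. Their plates choose among three states, so a Peierls argument applies. The layers of a smectic can be displaced continuously, and a slowly varying displacement costs very little. Moreover, hard-core gases have no known reflection positivity or correlation inequality to replace the contour method. This paper gives a proof that needs neither.

*The model.* We fix a compact body $\mathcal P$ and consider the grand canonical gas of non-overlapping translates of $\mathcal P$. Holding the particles parallel matters. With free rotation, the Landau–Peierls argument predicts that a smectic has no true periodic order in three dimensions [dGP93].

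The mechanism is easiest to see for a soft potential of McMillan's type [McM71], proportional to $N^{-1}J(x)(A-4\cos qx_1)$, at density of order $N$. It favors pairs whose first coordinates differ by a multiple of $2\pi/q$. Locally a density wave forms, and its phase behaves like an XY spin at inverse temperature $N$. Nothing favors order along the layers. To pass to hard particles, we choose a body for which two copies at relative position $x$ collide, on average over a tiny neighborhood of $x$, with the probability prescribed by the soft potential.

**Main result** *(informal statement).* There is a polyhedron whose hard-core gas has a smectic Gibbs state, and another whose gas has a columnar Gibbs state. In these states the density is modulated in exactly one, respectively two, directions. The remaining translations are unbroken, and truncated correlations tend to zero.

As far as we know, neither phase has been established before for a continuum particle system with a finite-range, translation-invariant interaction. For nematic order see [IVZ06, DG13, DGJ20]. Columnar order is known on lattices [HP22, He26], where the broken symmetry is discrete; see [BHW26] for crystallization in discrete hard-core models. In the continuum, periodic profiles were obtained in the mean-field limit [BL05], and solid-like order was obtained in models with a reference lattice [HMR14, GT22]. A fluid–solid transition for specially shaped hard particles was studied in [BLRW06]. In two dimensions, translation symmetry cannot be broken [Ri07]. The review [BL15] describes the general problem.

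Continuous symmetry breaking is usually proved by infrared bounds [FSS76] or, more recently, by Bayesian methods [GS22]. Both require special structure. We follow instead the block-spin method of Gawędzki and Kupiainen [GK83] and Balaban [Ba95], with polymer bookkeeping in the style of [BY90]. Our model is not covered by those works, so we give a complete argument. The mean-field step uses an idea of Lebowitz, Mazel and Presutti [LMP99], and the hard-core step uses the notion of quasi-randomness from [CGW89].

Our particles are built for the purpose. They are non-convex and resemble a fine brush. We prove nothing about convex particles such as spherocylinders, or about particles that rotate.

## 2. The model and main results

A *pair factor* is an even function $\chi:\mathbb R^3\to[0,1]$ that equals $1$ outside $[-10,10]^3$. At activity $z$, a configuration has weight $\frac{z^n}{n!}\prod_{i<j}\chi(x_i-x_j)$, and Gibbs states are defined by the DLR equations. Hard particles correspond to $\chi=1-\mathbf 1_{\mathcal P-\mathcal P}$. An *observable* is a bounded measurable function of the configuration in a bounded region, and $\tau_xO$ is the observable $O$ moved by $x$.

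Since $\chi\le1$, the $n$-point correlation functions are at most $z^n$. This gives moment bounds, subsequential convergence of finite-volume states on all observables, and $L^2$-continuity of $x\mapsto\tau_xO$ uniformly in the state.

**Definition 2.1.** A Gibbs state $\mu$ is an *$m$-periodic liquid* if there are linearly independent $\kappa_1,\dots,\kappa_m\in\mathbb R^3$ such that:

1. $\mu$ is invariant under translation by $x$ if and only if $\kappa_a\cdot x\in2\pi\mathbb Z$ for all $a$;
2. its one-particle density has a non-zero Fourier coefficient at each $\kappa_a$;
3. for all observables, $\mu(O_1\,\tau_xO_2)-\mu(O_1)\mu(\tau_xO_2)\to0$ as $|x|\to\infty$.

The case $m=1$ is a smectic, and $m=2$ is a columnar phase.

**Theorem 2.2 (Smectic and columnar order).** *For each $m\in\{1,2\}$ there are a compact polyhedron $\mathcal P\subset\mathbb R^3$ with connected interior and an activity $z$ such that the hard-core gas of translates of $\mathcal P$ has a Gibbs state that is an $m$-periodic liquid.*

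We deduce this from a more explicit statement. Let $g_1$ be even, positive on $(-\frac32,\frac32)^3$ and zero elsewhere, with $\int g_1=1$ and $|\hat g_1(k)|\le Ce^{-|k|^{1/2}}$. Put $g=g_1*\mathbf 1_{[-1/2,1/2]^3}$. Then $g$ is positive exactly on $(-2,2)^3$, and $\sum_{y\in\mathbb Z^3}g(x-y)=1$. Define
$$v(x)=\frac1N(g*g)(x)\Big(A-4\sum_{a=1}^m\cos qx_a\Big),\qquad z=Ne^{A-v(0)/2}.\tag{2.1}$$

**Theorem 2.3.** *Let $m\in\{1,2\}$. Take $A$ large, then $N$ large, then $q$ large, and then $\Delta>0$ small. Let $\chi=e^{-v}$, or let $\chi=1-\mathbf 1_{\mathcal F}$, where $\mathcal F=-\mathcal F\subset[-10,10]^3$ is a finite union of polyhedra and*
$$\sup_k\big|\widehat{(\chi-e^{-v})}(k)\big|\le\Delta.\tag{2.2}$$
*Then the gas at activity $z$ has a Gibbs state that is an $m$-periodic liquid, with $\kappa_a=qe_a+O(N^{-1/2})$.*

Lemma 4.5 provides a polyhedron for which $\mathcal F=\mathcal P-\mathcal P$ satisfies (2.2), so Theorem 2.2 follows.

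**Remark.** The proof works unchanged for $m=3$, where it gives a crystal.

### 2.1 Strategy of the proof

1. We define a class of weights for a lattice field of phases: a Gaussian part, a small local correction, and a dilute polymer gas. A general lemma integrates out massive variables while respecting this structure (Section 3).
2. We attach a phase to each cell of an auxiliary lattice, and show that the law of the phases belongs to the class (Section 4).
3. We show that the class is preserved by a block-spin transformation, with improving bounds (Section 5). The auxiliary lattice generates terms that tend to pin the phase. They average out because we make the lattice incommensurate with the layers.
4. We tune the auxiliary lattice so that the transformation can be iterated up to the size of the system. Following observables through the iteration determines all correlations at long distance (Section 6).

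Constants $C$ may depend on $A$ and $g$, and may change from line to line. Distances on lattices are in the sup norm.

## 3. Bad sites and polymers

### 3.1 Effective weights

Let $M=10^6$. Given a large $\beta$, let $L$ and $r$ be the largest powers of two below $\beta^{1/M}$ and $\exp((\log\beta)^{2/3})$, respectively. Put
$$c=e^{-\sqrt{\log\beta}},\qquad d=\lceil c^{-2}\rceil,\qquad p=L^{10},\qquad \epsilon=L^{-10^4}.$$
Thus $c^{-C}\ll r$ and $r^C=L^{o(1)}$ for every fixed $C$. An error of size at most $\beta^{-30}$ is called *negligible*.

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^m$, and let $\Lambda$ be a discrete three-dimensional torus whose side is a multiple of $128r$. For $\phi\in\mathbb T^\Lambda$ put $\eta_x=\sqrt\beta\,\nabla\phi_x\in\mathbb R^{3m}$, with forward differences represented in $(-\pi,\pi]$. A site is *bad* if $|\eta_x|>p$. On a ball of radius at most $20r$ without bad sites, $\phi$ has a real *lift* $f$, with $\phi=f/\sqrt\beta$ modulo $2\pi$ and $\nabla f=\eta$. Let $t_x$ be the maximum of $|\eta|$ within distance $10r$ of $x$.

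We pave $\Lambda$ by *blocks* of side $r$. A *polymer* $X$ is a union of $|X|$ blocks, connected through faces, edges or corners. Two polymers are *compatible* if they do not touch. Let $X^+$ be the set of sites at distance less than $r/2$ from $X$, and let $\mathsf b(X)$ be the number of bad sites in $X^+$. An *activity* $K(X,\phi)$ depends only on $\phi$ in $X^+$. We write $\Xi[K]$ for the sum of $\prod K(X)$ over all sets of pairwise compatible polymers.

For a function $F$ of $\phi$, expand $F(\phi+\alpha)=\sum_{j\in\mathbb Z^m}F_j(\phi)e^{ij\cdot\alpha}$ in a constant shift $\alpha\in\mathbb T$, and set
$$\|F(\phi)\|=\sum_j|F_j(\phi)|\exp\big(|j|^{1/M^2}/\log\beta\big).$$
This norm is submultiplicative.

Let $\omega\in\mathbb R$ be such that $\omega$ times the side of $\Lambda$ lies in $2\pi\mathbb Z$, and put $\Omega x=\omega(x_1,\dots,x_m)$. A family $u_x$ is *$\omega$-periodic* if $u_{x+x'}(\phi)=u_x(\phi(\cdot+x')-\Omega x')$ for $x'\in r\mathbb Z^3$, and likewise for activities. We identify a matrix $\vartheta\in\mathbb R^{3m}$ with the linear field $x\mapsto\vartheta x$.

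**Definition 3.1.** An *effective weight* at $\beta$, with real data $(\omega,\vartheta,Q,u,K)$, is a function
$$W(\phi)=\mathrm{const}\cdot e^{-\sum_xS_x-\sum_xu_x}\,\Xi[K]$$
in which $u$ and $K$ are $\omega$-periodic and the following hold.

(i) The $Q_x$ are the translates of a quadratic form in $\nabla f$, of range $r/8$, with
$$c|\nabla f_0|^2\le Q_0(f)\le c^{-1}\sum_x(1+|x|)^{-4}|\nabla f_x|^2.\tag{3.1}$$
If no bad site is within distance $r/4$ of $x$, then $S_x=Q_x(f+\vartheta)$. Otherwise $S_x=c|\eta_x|^2$.

(ii) The function $u_x$ has range $10r$. It satisfies $\|u_x\|\le\epsilon^{0.9}$ always, and $\|u_x\|\le\epsilon(1+t_x)^3$ when $t_x\le p$.

(iii) $\|K(X)\|\le\epsilon^{3/2}L^{-|X|}\beta^{\mathsf b(X)}$.

The *stiffness* $\mathbb A$ is the restriction of $Q_0$ to linear fields.

Observables are represented by marked polymers. Let $o$ consist of one or two sites, and let $o^*$ be the union of the $3\times3\times3$ arrays of blocks centered at their blocks. A *marked set* is a union of blocks $X\supset o^*$, each component of which meets $o$. Given an activity $\mathsf M$ on marked sets, define $W^{\mathsf M}$ by replacing $\Xi[K]$ in $W$ by
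$$\sum_X\mathsf M(X)\sum_{\mathcal X\text{ compatible with }X}\ \prod_{X'\in\mathcal X}K(X').$$
We put
$$\|\mathsf M\|_*=\sup_{X,\phi}|\mathsf M(X,\phi)|\,L^{|X\setminus o^*|}\beta^{-\mathsf b(X)}.$$

All our expansions group the supports of the factors in a term into connected components. When a marked set is present, the components that meet $o$ form the new marked set. This operation is linear in $\mathsf M$ and multiplicative over non-touching components.

We repeatedly use one counting bound. Suppose that objects are supported on polymers, and that those with support $Z$ have total weight at most $\delta\lambda^{-|Z|}$, with $\delta\le1$ and $\lambda$ large. Then, for $i=1,2$, the sets of at least $i$ objects whose supports have union $Y$ have total weight at most
$$\delta^i(C/\lambda)^{|Y|}.\tag{3.2}$$
To see this, extract $(C_1/\lambda)^{|Y|}$, and use $\sum_{Z\subset Y}C_1^{-|Z|}\le|Y|$ for large $C_1$.

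### 3.2 The integration lemma

Here $\psi\in\mathbb T^\Lambda$ is the phase field, with gradient $\eta$ and local lifts $f$. Each site $y$ also carries a variable $\xi_y$ in a Euclidean space of dimension at most $L^4$. We are given the following translation-covariant data.

- A form $Q$ satisfying (3.1) with $4c$ in place of $c$, and a matrix $|\vartheta|\le1$. We abbreviate $Q_y=Q_y(f+\vartheta)$, and define $S_y$ as in Definition 3.1.
- Seminorms $\mathsf n_y(\xi)\ge L^{-2}|\xi_y|$ and quadratic forms $h_y(\xi)\ge4c\,\mathsf n_y^2$, both of range $20$. Writing $\sum h_y=\frac12\langle\xi,H\xi\rangle$, we assume that $L^{-4}\le H\le L^4$, and that the kernel of $H^{-1/2}$ on $\mathbb Z^3$ is bounded by $L^4e^{-c|y-y'|}$.
- Functions $e_y\in\mathbb R\cup\{+\infty\}$, $\varrho_y\ge0$ and $J_{yy'}=-J_{y'y}$ of $(\psi,\xi)$. They have range $3d$ and are invariant under constant shifts of $\psi$. Also, $J_{yy'}=0$ if $|y-y'|>20$.

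Put $J_y=\sum_{y'}J_{yy'}$, $\bar e_y=e_y-\varrho_y$, and
$$\mathsf n_y^*=\max_{|y'-y|\le20}\mathsf n_{y'},\qquad a_y=1+\max_{|y'-y|\le2d}|\eta_{y'}|,\qquad\Gamma(s)=\min\{s^2,\ \beta^{1/2}+\beta^{-1/4}s^2\}.$$
Call $y$ *clean* if no bad site is within distance $2d$. We assume:

**(a)** For all $y$, $\ \bar e_y\ge4c|\eta_y|^2+\beta^{-3}|\xi_y|^2-L$.

**(b)** For clean $y$, $\ \bar e_y\ge4c\,\Gamma(\mathsf n_y)-c^{-10}a_y^2-L$ and $|J_{yy'}|\le c^{-3}a_y\mathsf n_y^*$.

**(c)** For clean $y$ with $\mathsf n_y^*\le\beta^{1/20}$, $\ \bar e_y\ge Q_y+J_y+4c\,\mathsf n_y^2-L^{-1/2}(\mathsf n_y^*)^2-L$.

**(d)** For clean $y$ with $\mathsf n_y^*\le p/L$, $\ \varrho_y=0$ and $|e_y-Q_y-J_y-h_y|\le\beta^{-1/8}$.

Let $T$ be $H^{-1/2}$ truncated at distance $d$. Then $T^*HT-1$ has finite range and is negligible. Write $\xi=T\gamma$, and let $\mathbb E$ be the expectation for which $\gamma$ is a standard Gaussian vector. A site is *rough* if it is bad, or $\mathsf n_y>p/L$, or $|\gamma_y|>\beta^3$. A block is *wild* if a rough site lies within distance $r/3$ of it, and *tame* otherwise.

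**Lemma 3.2 (Integration).** *Let $\mathsf k(Y,\psi,\xi)$ depend on the variables within distance $r/4$ of $Y$, and satisfy*
$$\|\mathsf k(Y)\|\le L^{-2|Y|}\exp\sum_{\mathrm{dist}(y,Y)\le r/4}\varrho_y .$$
*Then, for $\beta$ large,*
$$\int d\xi\,e^{-\sum e_y}\,\Xi[\mathsf k]=\mathrm{const}\cdot e^{-\sum S_y}\,\Xi[\mathsf z],$$
*where the activity $\mathsf z$ satisfies*
$$\big\|\mathsf z(Y)-\mathbb E[\mathsf k(Y)\mathbf 1_{Y\text{ tame}}]\big\|\le\beta^{-1/20}(C/L^2)^{|Y|}\beta^{\mathsf b(Y)}.\tag{3.3}$$
*The same holds for marked activities, with absolute values in place of norms, $|Y\setminus o^*|$ in place of $|Y|$, and $\beta^{-1/21}$ in (3.3).*

**Proof.** The main point is that wild regions carry a small weight even after we divide by the reference weight $e^{-\sum S_y}$.

*The expansion.* Write $\sum h_y=\sum(\frac12|\gamma_y|^2+h'_y)$, where $h'_y$ is a local quadratic form in $\gamma$ with negligible coefficients. Since $\sum J_y=0$,
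$$\sum e_y=\sum S_y+\tfrac12|\gamma|^2+\sum V_y,\qquad V_y=e_y-S_y-J_y-h_y+h'_y .$$
Write $V_D=\sum_{y\in D}V_y$. By (d), $|V_B|\le\beta^{-1/9}$ on a tame block $B$.

Fix a family of $\mathsf k$-polymers. For each tame block, write $e^{-V_B}=1+(e^{-V_B}-1)$. Do the same for each connected component $\mathcal C$ of the wild set that meets none of the polymers. Leave $e^{-V_{\mathcal C}}$ unexpanded for the components that meet one.

A term of the expansion specifies polymers, tame blocks and wild components. It carries indicators which state that these blocks are tame, that these sets are wild components, and that the remaining blocks of the polymers are tame. We take the support of a wild component to include the adjacent blocks. Every factor then depends only on $\psi$ and $\gamma$ within distance less than $r/2$ of its support. The expectation therefore factorizes over connected components, and this defines $\mathsf z$.

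The term consisting of a single $\mathsf k$-polymer gives $\mathbb E[\mathsf k(Y)\mathbf 1_{Y\text{ tame}}]$. In the other terms we bound $|e^{-V_{\mathcal C}}-1|$ by $e^{-V_{\mathcal C}}+1$. By (d), every non-zero $\varrho_y$ in the bound on a $\mathsf k$-polymer belongs to an unexpanded component.

*Components carrying the factor $1$.* We have $4c\,\mathsf n_y^2\le\sum_{|y'-y|\le2d}|\gamma_{y'}|^2$, a sum of at most $L^5$ squared Gaussians. So each wild block that is not within distance $r/3$ of a bad site yields a probability factor $e^{-L}$; blocks far enough apart are independent. Each bad site accounts for at most $216$ blocks of support, and $L^{432}\beta^{1/20}\le\beta$.

*Components carrying $e^{-V}$.* Let $D$ be their union. We claim that
$$\mathbb E\Big[e^{-\sum_{y\in D}(V_y-\varrho_y)}\,\mathbf 1_{\text{all blocks of }D\text{ are wild}}\Big]\le e^{-L|D|}.\tag{3.4}$$
The integrand depends only on $\gamma$ in $D^+$, so set $\gamma=0$ elsewhere. Including the Gaussian density, the exponent is $-\mathcal E$, where
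$$\mathcal E=\sum_{y\in D}(\bar e_y-S_y-J_y)+\sum_{y\notin D}(h_y-h'_y).$$

Let $F(s)$ be the sum of $|\eta_y|^2$ over the sites within distance $s$ of the bad sites of $D$. Then $F(r/4)\le Cr^3F(0)$. Since $(1+r^{-1/2})^{r/(200d)}\gg r^3$, there is $s\in[r/16,r/8]$ with
$$F(s+5d)\le(1+r^{-1/2})F(s-5d).$$
Let $U\subset D$ be the set of sites within distance $s$ of those bad sites. Let $\partial U$ consist of the sites of $U$ within distance $50$ of its complement. All sites of $\partial U$ and of $D\setminus U$ are clean, and
$$\sum_{y\in\partial U}a_y^2\le Cd^3\Big(r^3|D|+r^{-1/2}\sum_{y\in U}|\eta_y|^2\Big).\tag{3.5}$$

We now bound the parts of $\mathcal E$.

- For $y\in D\setminus U$ we have $Q_y\ge S_y-1$, and
$$\bar e_y-S_y-J_y\ge4c\,\Gamma(\mathsf n_y)-L^{-1/2}\Gamma(\mathsf n_y^*)-2L.$$
This is (c) if $\mathsf n_y^*\le\beta^{1/20}$. Otherwise it follows from (b), because $c^{-C}(a_y^2+a_y\mathsf n_y^*)\ll L^{-1/2}\Gamma(\mathsf n_y^*)$.
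- For $y\in U$ we have $S_y=c|\eta_y|^2$. Apply (a) to one half of $\bar e_y$. To the other half apply (b) if $y\in\partial U$, and (a) otherwise.
- By antisymmetry, $\sum_UJ_y$ involves only pairs that cross the boundary of $U$. For these, $|J_{yy'}|\le c^2\Gamma(\mathsf n_y^*)+c^{-9}a_y^2$.
- For $y\notin D$, use $h_y\ge4c\,\Gamma(\mathsf n_y)$.

Each negative $\Gamma$-term is dominated by the positive ones at nearby sites. By (3.5), the terms $c^{-C}a_y^2$ are dominated by $c\sum_U|\eta_y|^2$, up to $L^2r^3|D|$. Finally, $\Gamma(\mathsf n_y)\ge\beta^{-1}|\xi_y|^2$ and $|\xi|^2\ge\frac12L^{-4}|\gamma|^2$. Hence
$$\mathcal E\ge\frac c2\sum_{y\in U}|\eta_y|^2+\frac c2\sum_{y\notin U}\Gamma(\mathsf n_y)+2\beta^{-4}|\gamma|^2-2L^2r^3|D|.$$

Every block of $D$ is near a rough site, and every site of $U$ is near a bad one. So the right side is at least $L^{17}|D|+\beta^{-4}|\gamma|^2$. Integrating over $\gamma$ in $D^+$ costs at most $e^{L^5|D|}$, which proves (3.4).

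Thus every object other than a $\mathsf k$-polymer has weight at most $\beta^{-1/20}L^{-2|Z|}$, where $Z$ is its support, times $\beta$ for each bad site that it contains. Now (3.2) gives (3.3). For a marked activity, multiply it by $L^{-108}$, apply the same bounds and use linearity. ∎

## 4. From particles to phases

In this section $\beta=N$. Positive constants $c_0$ may depend on $A$, but not on $N$.

### 4.1 The mean-field problem

For a function $\nu\ge0$ on $\mathbb T$, with normalized Haar measure, let
$$X(\nu)=(\rho,\sigma_1,\dots,\sigma_m)=\int(1,e^{i\theta_1},\dots,e^{i\theta_m})\,\nu .$$
For $\alpha\in\mathbb T$, let $R_\alpha$ multiply $\sigma_a$ by $e^{i\alpha_a}$. Put
$$E(X)=\tfrac A2\rho^2-2\sum_a|\sigma_a|^2,\qquad\mathrm{Ent}(\nu|\nu')=\int\Big(\nu\log\frac\nu{\nu'}-\nu+\nu'\Big),$$
and $\mathsf f(\nu)=\mathrm{Ent}(\nu|e^A)+E(X(\nu))$.

**Lemma 4.1.** *For $A$ large, the minimizers of $\mathsf f$ are the rotations of a single $\bar\nu$, whose moments $\bar X$ have $\bar\sigma_a>0$. Moreover,*
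$$\mathsf f(\nu)-\min\mathsf f\ge c_0\min_\alpha|X(\nu)-R_\alpha\bar X|^2.$$

**Proof.** Let $\mathsf i$ be the Legendre transform of $\log I_0$, where $I_0$ is the modified Bessel function. Minimizing at fixed moments gives, up to a constant,
$$\rho\log\rho-\rho+\tfrac A2(\rho-1)^2+\sum_a\big(\rho\,\mathsf i(s_a)-2\rho^2s_a^2\big),\qquad s_a=|\sigma_a|/\rho\le1 .$$
A critical point $s>0$ corresponds to a solution $t=\mathsf i'(s)$ of $I_1(t)/(tI_0(t))=1/(4\rho)$. The left side equals $\sum_k2/(t^2+j_k^2)$, where the $j_k$ are the positive zeros of $J_0$. It decreases from $\frac12$ to $0$ with non-zero derivative. So for $\rho$ near $1$ there is a unique minimizing $s$, which is positive, non-degenerate and smooth in $\rho$.

For large $A$, the minimum in $\rho$ is near $1$, where the remaining function is strictly convex. The growth at infinity is quadratic. ∎

### 4.2 The auxiliary fields

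Fix $\omega$ and $|\vartheta|\le1$. Choose a matrix $\mathsf a=1+O(1/q)$, continuous in $\vartheta$, such that
$$q\,\mathsf a_{ab}\equiv\omega\delta_{ab}+N^{-1/2}\vartheta_{ab}\pmod{2\pi}\qquad(a\le m).\tag{4.1}$$
We put the gas on the torus $\mathbb R^3/\mathsf a(\mathcal L\mathbb Z^3)$, where $\mathcal L$ is the side of $\Lambda$, and use coordinates $s=\mathsf a^{-1}x$. A particle in the cell $y+[0,1)^3$ receives the *mark*
$$\theta_i=\big(q\,\mathsf a(s_i-y)\big)_{a\le m}+\Omega y\in\mathbb T.$$
We order the particles of each cell at random and call the first $N^2$ *visible*. A cell with more particles *overflows*.

Let $\mathcal Y$ be the space of families $(\Phi_w)$ of moment vectors, indexed by $w\in L^{-1}\mathbb Z^3\cap[-2,3)^3$, with squared norm $L^{-3}\sum|\Phi_w|^2$. For a measure $\nu$ on $[0,1)^3\times\mathbb T$, put
$$(G\nu)_w=\int g(w-s)\,(1,e^{i\theta_1},\dots,e^{i\theta_m})\,d\nu.$$
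Let $\Phi_y^0\in\mathcal Y$ be the image under $G$ of $N^{-1}$ times the empirical measure of the visible particles of cell $y$.

For any field $(\Phi_y)$ and any mesh point $w\in L^{-1}\mathbb Z^3$, define the sum of $125$ terms
$$\Phi(w)=\sum_yR_{\vartheta(y-w)/\sqrt N}\,\Phi_{y,w-y}.$$
By (4.1),
$$\mathcal U:=NL^{-3}\sum_wE(\Phi^0(w))=\tfrac12\sum_{i,i'\text{ visible}}\tilde v(x_i,x_{i'}),$$
where $\tilde v$ is $v$ with $g*g$ replaced by a Riemann sum in the coordinates $s$. Poisson summation gives $|\tilde v-v|\le e^{-2L^{1/3}}$ for $q$ large.

Let $\delta_0=1/(250A)$, and let $\mathcal G$ be the centered Gaussian density on $\mathcal Y$ with covariance $\delta_0/N$. Put $E'(X)=A\rho^2-2\sum|\sigma_a|^2/(1+2/A)$. Completing the square at each $w$ gives
$$e^{-\mathcal U}=\mathrm{const}\int\prod_y\mathcal G(\Phi_y-\Phi_y^0)\,d\Phi_y\ \exp\Big(-NL^{-3}\sum_wE'(\Phi(w))\Big).\tag{4.2}$$

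Take the Poisson process of intensity $Ne^A$ as reference. The Gibbs weight is then $e^{-\mathcal U}\prod_y\Psi_y$. Here $\Psi_y$ collects the factors $\chi$, $e^{-v(0)/2}$ and $e^{\mathcal U}$ that belong to particles and pairs whose lexicographically first cell is $y$. Inserting (4.2) defines a joint probability measure for the particles and $\Phi$. Its particle marginal is the Gibbs measure.

Let $P(\Phi)$ be the density that $\Phi^0_y$ plus the Gaussian noise would have for a Poisson process of intensity $Ne^A$ on $[0,1)^3$, with *independent uniform* marks and all particles visible. It is invariant under $R_\alpha$. Its rate function is
$$I(\Phi)=\min\Big\{\int\mathrm{Ent}(\nu(s,\cdot)|e^A)\,ds+\frac{|n|^2}{2\delta_0}\ :\ G\nu+n=\Phi\Big\}.\tag{4.3}$$
The minimizer is $\nu=e^{A+G^*\lambda}$, $n=\delta_0\lambda$, with $\lambda=\nabla I(\Phi)$. The operator $G^*:\mathcal Y\to L^\infty$ is bounded uniformly in $N$. So the minimizer is smooth in $\Phi$ on bounded sets, uniformly in $N$.

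Use these minimizers in every cell, rotated as in the definition of $\Phi(w)$, and put $\nu_w=\int g(w-s)\nu(s,\cdot)\,ds$. Since $L^{-3}\sum_wg(w-s)=1$,
$$\sum_yI(\Phi_y)+L^{-3}\sum_wE'(\Phi(w))=\mathrm{const}+L^{-3}\sum_w\mathfrak e_w,$$
$$\mathfrak e_w=\mathsf f(\nu_w)-\min\mathsf f+\int g(w-s)\,\mathrm{Ent}(\nu(s,\cdot)|\nu_w)\,ds+\mathfrak n_w.\tag{4.4}$$
Here $\mathfrak n_w$ is a positive definite quadratic form in the deviation of the $125$ noise variables at $w$ from their optimal value, which is a linear function of $X(\nu_w)$. Each of the three parts of $\mathfrak e_w$ is non-negative. All three vanish at $\bar\Phi=G\bar\nu+\bar n$ when $\vartheta=0$, where $\bar n$ is the optimal noise.

We define the *phase* $\phi_y$ by requiring that $R_{\phi_y}\bar\Phi$ be the point of the orbit of $\bar\Phi$ nearest to $\Phi_y$, and write
$$\Phi_y=R_{\phi_y}(\bar\Phi+\zeta_y/\sqrt N).$$
Let $W(\phi)$ be the density of the phases. Let $\pi_y$ be the Poisson measure in cell $y$, multiplied by $\mathcal G(\Phi_y-\Phi_y^0)/P(\Phi_y)$. Then
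$$W(\phi)=\mathrm{const}\int d\zeta\,e^{-\sum e_y}\int\prod_yd\pi_y\prod_y\Psi_y,\qquad e_y=N\mathcal D_y-\log\varpi(\Phi_y).\tag{4.5}$$
In this formula, $\mathcal D_y$ is the average of $\mathfrak e_w$ over the mesh points in the cells within distance $8$ of $y$. The factor $\varpi$ is $Pe^{NI}$ times the Jacobian of $(\phi_y,\zeta_y)$, normalized by $\varpi(\bar\Phi)=1$. It is zero outside the range of these coordinates.

**Lemma 4.2.** *After a local shift $\zeta=\zeta^*(\phi)+\xi$, the functions $e_y$ satisfy the hypotheses of Section 3.2, with $\varrho_y=\delta_1|\zeta_y|^2\mathbf 1\{|\zeta_y|>N^{1/4}\}$ for a small $\delta_1>0$ independent of $N$. The stiffness of $Q$ lies between two positive constants independent of $N$.*

**Proof.** We first show that
$$N\mathcal D_y\ge c_0\big(|\zeta_y|^2+\beta\,\mathrm{dist}(\nabla\phi_y+\vartheta/\sqrt\beta,\,0)^2\big).\tag{4.6}$$
In each cell within distance $8$, choose a mesh point $w$ with $\mathfrak e_w\le C\mathcal D_y$. By Lemma 4.1, $X(\nu_w)$ is within $C\sqrt{\mathcal D_y}$ of the orbit of $\bar X$. Also,
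$$\int g(w-s)\,\|\nu(s,\cdot)-\nu_w\|_1\,ds\le C\sqrt{\mathcal D_y}.$$
This follows from Pinsker's inequality if $\mathcal D_y\le1$, and from the bound on the total mass otherwise.

Taking the points $w$ near the centers of the cells, the regions where $g(w-s)\ge c_0$ overlap. So the moments of $\nu$ in all cells within distance $7$ are within $C\sqrt{\mathcal D_y}$, in $L^1$, of one point of the orbit. The terms $\mathfrak n_w$ then control the noise. This gives (4.6).

Next, Fourier inversion after tilting by $\lambda$ shows that $Pe^{NI}$ is a constant times
$$\mathbb E_t\exp\Big(N\int\big(e^{iG^*t/\sqrt N}-1-iG^*t/\sqrt N\big)\,\nu\Big),$$
where $t$ is Gaussian with covariance $\delta_0^{-1}$. The exponent has non-positive real part, and $G^*t$ has bounded variance at every point. So this expression is at most $1$. Near $\bar\Phi$ it equals
$$\mathbb E_t\,e^{-\frac12\int|G^*t|^2\bar\nu}+O\big(N^{-1/2}(1+|\zeta_y|)\big),$$
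and the first term is bounded below by Jensen's inequality. Therefore $\varpi\le C(1+|\zeta_y|)^m$ everywhere, and $\log\varpi=O(N^{-1/4})$ for $|\zeta_y|\le N^{1/4}$.

Let $\mathfrak h_y(f+\vartheta,\zeta)$ be the quadratic Taylor term of $N\mathcal D_y$. It has range at most $20$, is bounded uniformly in $N$, and is coercive by (4.6). For fields of size at most $CN^{1/20}$, the Taylor remainder is $O(N^{-1/3})$.

Put $h_y(\xi)=\mathfrak h_y(0,\xi)$ and $\mathsf n_y=|\xi_y|$. The operator $H$ has bounded range and satisfies $c_0\le H\le C$. By polynomial approximation, $H^{-1}$ and $H^{-1/2}$ decay exponentially at a rate independent of $N$.

Let $\zeta^*$ be the minimizer of $\sum\mathfrak h_y(f+\vartheta,\cdot)$, with its kernel truncated at distance $d$. Set $\zeta_y^*=0$ if a bad site lies within distance $d+1$. Let $Q_y=\mathfrak h_y(f+\vartheta,\zeta^*)$. Let $\lambda_y(\xi)$ be the cross term in $\mathfrak h_y(f+\vartheta,\zeta^*+\xi)$, set to zero if a bad site lies within distance $3d/2$. Define
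$$J_{yy'}=\lambda_y(\mathbf 1_{y'}\xi)-\lambda_{y'}(\mathbf 1_y\xi).$$
For clean $y$, the sum $\sum_{y'}\lambda_{y'}(\mathbf 1_y\xi)$ is a first variation at the truncated minimizer. So it is negligible times $\mathsf n_y^*$, and $J_y=\lambda_y(\xi)$ up to this error.

Now (a) and (b) follow from (4.6), and (c) and (d) follow from the Taylor expansion. Coercivity and exponential decay give the bounds on $Q$. ∎

### 4.3 The particles as a polymer gas

**Lemma 4.3.** *For $q$ large and then $\Delta$ small, the particle integral in (4.5) equals $\Xi[\mathsf k]$, where $\mathsf k$ is $\omega$-periodic and*
$$\|\mathsf k(Y)\|\le\beta^{-|Y|}\exp\sum_{y\in Y}\varrho_y.$$

**Proof.** Call a cell *large* if $|\zeta_y|>N^{1/4}$, and *huge* if $|\Phi_y|>N^3$. We estimate $\mathsf k(Y,\phi+\alpha)$ for complex $\alpha$ with
$$|\mathrm{Im}\,\alpha|\le N^{-3}\big(1+\max_Y|\Phi_y|\big)^{-1}.$$
Only $\mathcal G$ depends on $\alpha$. Since $|\Phi_y^0|\le CN$, its modulus changes by a bounded factor in this strip. Passing from the supremum on the strip to the norm costs at most $\exp(L^{1/4}+\frac14\sum\varrho_y)$.

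*Single cells.* As $q\to\infty$, the marks become uniform and independent of the positions, by the Riemann–Lebesgue lemma. The convergence of the integrals below is uniform over non-huge $\Phi_y$ and over the parameters. For $q$ large we obtain three bounds.

- If $y$ is not large, then $|\int d\pi_y-1|+|\pi_y|(\text{overflow})\le e^{-N}$. Indeed, overflow has Poisson probability at most $e^{-N^2}$, while $P\ge e^{-CN}$.
- If $y$ is not huge, then $\int d|\pi_y|\le C$. Indeed, overflow is less likely than having exactly $N^2$ particles.
- If $y$ is huge, then $\int d|\pi_y|\le e^{CN^2|\Phi_y|}=e^{o(\varrho_y)}$. This uses $P\ge e^{-CN}\mathcal G$.

*The expansion.* Let $\Psi_y^{\rm soft}$ be $\Psi_y$ for $\chi=e^{-v}$. Write $\Psi_y=1+\Psi'_y+\Psi''_y$, with $\Psi'_y=\Psi_y^{\rm soft}-1$, and expand the product. For cells farther than $15$ from all selected factors, also expand $\int d\pi_y=1+(\int d\pi_y-1)$. The support of a selected item is the union of the blocks within distance $15$ of its cell. Grouping the supports defines $\mathsf k$.

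We claim that each term is bounded by $\exp(\frac12\sum\varrho_y)$ times a factor $e^{-L^{1/3}/C}$ for each selected item. By (3.2), this proves the lemma.

We have $|\Psi'_y|\le2$ always, and $|\Psi'_y|\le e^{-L^{1/3}}$ unless a nearby cell overflows. Near a large cell, the small factor can be borrowed from $\varrho_y\ge\delta_1\sqrt N$. Also $|\Psi''_y|\le e^{CN^3}$, which near a huge cell is absorbed by $\varrho_y$ in the same way.

It remains to treat the factors $\Psi''_y$ that are not near a huge cell. Choose a fixed fraction of them, at mutual distances greater than $100$, such that every other one is within distance $100$ of a chosen one. Write each chosen factor as a telescopic sum over pairs $(i,i')$, each summand containing $(\chi-e^{-v})(x_i-x_{i'})$. Expand the nearby selected factors as differences of products.

Fix all particles except the chosen pairs. The integrals over different chosen pairs factorize. In each one, the rest of the integrand is a sum of terms of the form
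$$f_1(x_i)\,f_2(x_{i'})\,f_3(x_i,x_{i'}).$$
Here $f_1$ and $f_2$ are bounded. The function $f_3$ comes from $\mathcal G$ and $\tilde v$, and is smooth on the two cells, with bounds depending only on $N$ and $q$. It is therefore an absolutely convergent sum of products.

By (2.2) and Plancherel's theorem, the integral is at most $C(N,q)\Delta$. The number of pairs has finite Poisson mean. For $\Delta$ small, this supplies the required factor for all selected items within distance $100$. ∎

**Proposition 4.4.** *The law $W$ of the phases is an effective weight at $\beta=N$, with the prescribed $\omega$ and $\vartheta$, with $u=0$, and with stiffness between $2/C_0$ and $C_0/2$, where $C_0$ is independent of $N$.*

*Inserting one or two observables located at $o$ gives a marked weight $W^{\mathsf M}$, with $\|\mathsf M\|_*$ bounded uniformly in their positions. If the inserted function $O$ depends only on $\Phi$ within distance $10$ of $o$, and $|O|\le1$, then $\|\mathsf M\|_*\le2$ and*
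$$\mathsf M(o^*)=\mathbb E[O\mathbf 1_{o^*\text{ tame}}]+O(L^{-1})\quad\text{when }\mathsf b(o^*)=0.$$

**Proof.** Apply Lemma 3.2 and take $K=\mathsf z$. For observables of the particles, include a connected cover of their supports in the marked set. In the proof of Lemma 4.3, bound the finitely many factors near these supports by their suprema. A function of $\Phi$ simply multiplies the marked activity of the constant $1$. ∎

### 4.4 The particle

**Lemma 4.5.** *For every $\Delta>0$ there is a compact polyhedron $\mathcal P$ with connected interior such that $\mathcal F=\mathcal P-\mathcal P$ lies in $[-10,10]^3$ and satisfies (2.2).*

**Proof.** Pave the half-space $x_3\ge0$ by cubes of side $\delta$. Keep each cube independently, with probability equal to the value of $1-e^{-v}$ at its center. Let $\mathcal F_0$ be the union of the kept cubes and their images under $x\mapsto-x$, and put $D=\mathbf 1_{\mathcal F_0}-(1-e^{-v})$. Then
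$$\int|\hat D|^4=C\int D(x_1)D(x_2)D(x_3)D(x_1+x_2-x_3).$$
The expectation of this integral tends to $0$ with $\delta$. Indeed, outside a set of vanishing volume the four factors are independent, and each has mean $O(\delta)$. Since $\hat D$ is uniformly Lipschitz, some realization has $\sup|\hat D|\le\Delta/2$ when $\delta$ is small.

Let $\mathcal H=[0,\delta]^2\times\{0\}$. Each kept cube equals $\ell-\mathcal H$ for a vertical segment $\ell$ of length $\delta$. Let $\mathcal P_0$ be the union of $\mathcal H$, these segments, a vertical spine of length $5$ rising from the origin, and horizontal segments joining each $\ell$ to the spine.

The difference of two segments has zero volume, and so does the difference of two horizontal pieces. Hence $\mathcal P_0-\mathcal P_0$ differs from $\mathcal F_0$ by a set of volume at most $10\delta^2$. Let $\mathcal P$ be the sum of $\mathcal P_0$ and a sufficiently small cube. ∎

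## 5. The renormalization group

Let $\beta'=\beta L$, and denote the parameters associated with $\beta'$ by primes. Note that $c/c'\to\infty$, while $L'\le2L^{1+1/M}$. The sites $y$ of the coarse torus $\Lambda'=\Lambda/L$ label the cells $\square_y=Ly+[0,L)^3$. Put
$$g_y(x)=g(x/L-y),\qquad(\mathcal Af)_y=L^{-3}\sum_xg_y(x)f_x.$$
Let $\bar\phi_y$ minimize $\sum_xg_y(x)\,\mathrm{dist}(\phi_x,\cdot)^2$, with ties broken covariantly. Define
$$W'(\psi)=\int d\phi\,W(\phi)\prod_y\exp\Big(-\frac{\beta'}2\,\mathrm{dist}(\psi_y,\bar\phi_y)^2\Big).\tag{5.1}$$
This multiplies the integral of every weight, marked or not, by the same constant.

**Proposition 5.1.** *Let $\beta$ be large, and let the side of $\Lambda'$ be a multiple of $128r'$. Let $W$ be an effective weight with $|\vartheta|\le L^{-2}$, with stiffness between $C_0^{-1}$ and $C_0$, and with*
$$\mathrm{dist}(jr\omega,2\pi\mathbb Z)\ge1/|j|\qquad\text{for all integers }0<|j|\le L^{1/10}.\tag{5.2}$$
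*Then $W'$ is an effective weight at $\beta'$, with*
$$\omega'=L\omega,\qquad|\vartheta'-L^{3/2}\vartheta|+|\mathbb A'-\mathbb A|\le\epsilon^{1/2}.$$
*A marked weight $W^{\mathsf M}$ is mapped to $W'^{\,\mathsf M'}$, with $\|\mathsf M'\|_*\le(1+L^{-1/2})\|\mathsf M\|_*$.*

The rest of this section is the proof.

### 5.1 The Gaussian part

Write $\sum Q_x(f)=\frac12\langle f,\hat Qf\rangle$, and set
$$H=\hat Q+L\mathcal A^*\mathcal A,\qquad\mathcal B=LH^{-1}\mathcal A^*$$
on $\mathbb Z^3$. Thus $\mathcal Bf'$ minimizes $\sum Q_x(f)+\frac L2|f'-\mathcal Af|^2$. The operator $\mathcal B$ reproduces affine fields, since $\hat Q$ annihilates them and $g$ is even.

**Lemma 5.2.** *There is $\mu_0>0$, depending only on $C_0$ and $g$, such that $H^{-1/2}$ decays at rate $\mu_0$ per cell, with prefactor $CL$. Moreover $L^{-2}/C\le H\le C/c$ and $H^{-1}(x,x)\le C/c$. For $0\le i\le6$,*
$$|\nabla_x^i\mathcal B(x,y)|\le CL^{-i}e^{-\mu_0|x/L-y|},$$
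*and for $1\le i\le6$ and $|s|,|s'|\le L$,*
$$|\nabla_x^iH^{-1}(x+s,x+s')|\le CL^{-i}.$$

**Proof.** Fix $k\in[-\pi,\pi]^3$. The span of the waves $e^{i(k+2\pi l)\cdot x/L}$, with $l\in(\mathbb Z/L\mathbb Z)^3$, is invariant under $H$. On this span, $L^2H$ is the matrix
$$\mathcal H_{ll'}=D_l\delta_{ll'}+\hat g_l\hat g_{l'},\qquad D_l=L^2\hat Q\big((k+2\pi l)/L\big).$$
The multipliers $\hat g_l$ of $\mathcal A$ decay faster than any power of $|l|$, uniformly in $L$ and for $|\mathrm{Im}\,k|\le1$. Also, $\hat g_0=1$ at $k=0$.

For $|l|\le L^{1/2}$, $D_l$ is the symbol of $2\mathbb A$ at $k+2\pi l$, up to $O(r^C|k+2\pi l|^3/L)$. For larger $l$, (3.1) gives $D_l\ge c|l|^2/C\gg1$. Thus $D_l$ is coercive except when $l=0$ and $k$ is small, and in that case the rank-one term controls the missing component. So $\mathcal H\ge C^{-1}\mathrm{diag}(1+D_l)$.

Adding an imaginary part of size $\mu_0$ to $k$ changes $D_l$ by $O(\mu_0(1+|l|))$ in the first range, and by $O(r^C|l|)$ in the second. So $\mathrm{Re}\,\mathcal H\ge1/C$ in a fixed strip. There, $\mathcal H^{-1}$ and $\mathcal H^{-1/2}=\frac2\pi\int_0^\infty(\mathcal H+s^2)^{-1}ds$ are analytic and bounded. Shifting the contour gives the exponential decay.

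The symbol of $\mathcal B$ is $b=\mathcal H^{-1}\hat g$. It satisfies $D_lb_l=\hat g_l(1-\sum_{l'}\hat g_{l'}b_{l'})$, so it decays rapidly in $l$. This gives the derivative bounds on $\mathcal B$.

The same equation and its adjoint show that the off-diagonal entries of $\mathcal H^{-1}$ decay rapidly in both indices. Only these entries make $H^{-1}(x+s,x+s')$ depend on $x$. Finally, the diagonal entries contribute at most $CL^{-1}\sum_lc^{-1}(1+|l|^2)^{-1}\le C/c$ to $H^{-1}(x,x)$. ∎

Let $f'$ be a lift of $\psi$ near $y$. For $x\in\square_y$, define the *background*
$$b_x=L^{-1/2}\Big(f'_y+\sum_{|y'-y|\le d'}\mathcal B(x,y')(f'_{y'}-f'_y)\Big),$$
and write $\phi_x=(b_x+\xi_x)/\sqrt\beta$. If a bad coarse site lies within distance $d'+1$ of $y$, write $\phi_x=\psi_y+\xi_x/\sqrt\beta$ instead. In both cases $\xi_x\in(-\pi\sqrt\beta,\pi\sqrt\beta]^m$. Near a clean site, up to negligible errors,
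$$|\nabla^ib|\le CL^{-1/2-i}\max_{|y'-y|\le2d'}|\eta'_{y'}|\qquad(1\le i\le6).\tag{5.3}$$

### 5.2 Integrating the fluctuations

We apply Lemma 3.2 with the primed parameters. Let $e_y$ be the average, over $|y'-y|\le3$, of
$$\sum_{x\in\square_{y'}}S_x+\frac{\beta'}2\,\mathrm{dist}(\psi_{y'},\bar\phi_{y'})^2.$$
Set $e_y=\infty$ if $\xi$ leaves its range in these cells. Put
$$\mathsf n_y^2=\sum_{x\in\square_y}\big(|\nabla\xi_x|^2+L^{-2}|\xi_x|^2\big),\qquad\varrho_y=(\log\beta)\,\#\{\text{bad fine sites in }\square_y\}.$$

Consider the same average for the real quadratic expression $\sum Q_x(b+\xi+\vartheta)+\frac12|f'-\sqrt L\mathcal A(b+\xi)|^2$. Up to negligible errors, it splits as
$$Q_y^1(f'+L^{3/2}\vartheta)+\lambda_y(\xi)+h_y(\xi),$$
where $\lambda_y$ is linear and $h_y$ is quadratic in $\xi$. Set $\lambda_y=0$ within distance $3d'/2$ of a bad coarse site, and put
$$J_{yy'}=\lambda_y(g_{y'}\xi)-\lambda_{y'}(g_y\xi).$$
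As in Lemma 4.2, for clean $y$ we have $J_y=\lambda_y(\xi)$ up to negligible times $\mathsf n_y^*$. The bound on $J_{yy'}$ in (b) follows from (3.1) and (5.3).

The Poincaré inequality gives $h_y\ge(c/C)\,\mathsf n_y^2$ and $Q_y^1(f')\ge(c/C)|\nabla f'_y|^2$. Lemma 5.2 gives the upper bound in (3.1) with constant $C/c$. Since $c/c'\to\infty$, these are the required bounds. The stiffness of $Q^1$ is $\mathbb A$, up to a negligible error.

*Conditions (a) and (b).* The Poincaré inequality also holds for $\mathbb T$-valued fields, by averaging over paths. Moreover,
$$\mathrm{dist}(\bar\phi_y,\alpha)^2\le4L^{-3}\sum_xg_y(x)\,\mathrm{dist}(\phi_x,\alpha)^2\qquad\text{for every }\alpha.$$
Summing over the cells that enter $e_y$, we therefore have
$$|\eta'_y|^2+\sum_x\big(|\eta_x|^2+L^{-2}\beta\,\mathrm{dist}(\phi_x,\psi_y)^2\big)\le\frac Cc(e_y+1).\tag{5.4}$$
This gives $\varrho_y\le\frac12(e_y+1)$ and (a).

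If $y$ is clean and $|\xi|\le\sqrt\beta/10$ on these cells, then (5.3) and (5.4) bound $\mathsf n_y^2$ by $C(e_y+1)/c+Ca_y^2$. Otherwise the left side of (5.4) is at least $\beta/(CL^2)$, whereas $\Gamma(\mathsf n_y)\le\beta^{4/5}$. This proves (b).

*Conditions (c) and (d).* If $y$ is clean and $\mathsf n_y^*\le\beta'^{1/20}$, then all phases near $y$ lie in a small ball. So $\bar\phi$ is the linear average, and the pinning term is exactly quadratic. By (5.3), $|\nabla b|\le L^{-1.4}p$. If $\mathsf n_y^*\le p'/L'$, there are thus no bad fine sites nearby, and (d) follows.

In general, $S_x$ differs from $Q_x(b+\xi+\vartheta)$ only if $m_x:=\max_{|x'-x|\le r}|\nabla\xi_{x'}|\ge p/2$. For such $x$,
$$S_x\ge\tfrac c2|\nabla\xi_x|^2-c|\nabla b_x|^2.$$
The constant and linear parts of $Q_x(b+\xi+\vartheta)$ in $\xi$ are at most $r^CL^{-1.4}m_x^2$ in absolute value. The total loss, including $\varrho_y$, is at most $L^{-1}(\mathsf n_y^*)^2$. This proves (c).

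*The activity $\mathsf k$.* For each coarse block $B$, let $U_B$ be the sum of $u_x$ over the fine sites in $B$. Expand $\prod_B(1+(e^{-U_B}-1))\,\Xi[K]$. The support of a fine polymer is the union of the coarse blocks that it meets. Grouping the supports gives $e^{-\sum u_x}\Xi[K]=\Xi[\mathsf k]$.

The factors $\beta^{\mathsf b(X)}$ are covered by $\varrho$. Apart from them, the weights are as follows.

- A block has weight at most $\epsilon^{0.9}L^4$.
- The fine polymers with a given support of at most $8$ blocks have total weight at most $\epsilon^{3/2}L^4$.
- A fine polymer with support $Z$, where $|Z|>8$, has at least $L|Z|/32$ fine blocks. These polymers have total weight at most $\epsilon^2L^{-3|Z|}$.

By (3.2), $\|\mathsf k(Y)\|\le\epsilon^{0.85}(C/L^3)^{|Y|}$, and the terms with at least two objects contribute at most $\epsilon^{1.7}(C/L^3)^{|Y|}$. Lemma 3.2 now gives
$$W'=\mathrm{const}\cdot e^{-\sum S_y^1}\,\Xi[\mathsf z],$$
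where $S^1$ is built from $Q^1$ and $L^{3/2}\vartheta$.

### 5.3 The new polymer activity

Put $\mathsf E(Y)=\mathbb E[\mathsf k(Y)\mathbf 1_{Y\text{ tame}}]$ if $|Y|\le8$, and $\mathsf E(Y)=0$ otherwise. Multiply $\Xi[\mathsf z]$ by $\prod_Y(1+(e^{-\mathsf E(Y)}-1))$, expand and group. This gives
$$\Xi[\mathsf z]=e^{\sum\mathsf E(Y)}\,\Xi[K'].$$
The one-object terms of $K'(Y)$ add up to $\mathsf z(Y)+e^{-\mathsf E(Y)}-1$, in which the first order cancels. By (3.3), (3.2) and $\beta^{-1/20}\le\epsilon^2$,
$$\|K'(Y)\|\le\epsilon^{1.7}(C/L'^2)^{|Y|}\beta'^{\,\mathsf b(Y)}.$$
This implies Definition 3.1(iii).

### 5.4 The new local terms

Let $\bar u_x=\mathbb E\,u_x$ if the coarse block of $x$ has no bad site within distance $r'/3$, and let $\bar u_x=0$ otherwise. Put $\mathsf G_y=\sum_xg_y(x)\bar u_x$. The bounds of Section 5.2 give
$$-\sum_Y\mathsf E(Y)=\sum_y(\mathsf G_y+\mathsf R_y),\qquad\|\mathsf R_y\|\le\epsilon^{1.4},$$
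where each remainder has been assigned to a corner of its polymer.

**Lemma 5.3.** *There are a constant $P_0$, a linear form $P_1$ and a quadratic form $P_2$ in $\eta'$, translation invariant and of range $2d'$, such that, whenever $t=t'_y\le p'$,*
$$\|\mathsf G_y-P_0-P_{1,y}-P_{2,y}\|\le\epsilon L^{-1/2}(1+t)^3$$
*in the primed norm. The coefficients of $P_1$ are $O(\epsilon L^2)$, and those of $P_2$ are $O(\epsilon r^C)$.*

**Proof.** The function $u_x$ depends on at most $r^C$ components of $\xi$. By Lemma 5.2, their covariance lies between $c/C$ and $r^C$. We may therefore differentiate $\mathbb E\,u_x$ in the mean and in the covariance by differentiating the Gaussian density. By (5.3), the derivatives of order at most $4$ are bounded by
$$\epsilon r^C(1+tL^{-3/2})^3.\tag{5.5}$$
The event $t_x>p$ makes a negligible contribution.

The harmonic $j=0$ depends on $b$ only through $\nabla b=O(tL^{-3/2})$. Let $P_0+P_1+P_2$ be its second-order Taylor polynomial in $\nabla b$, summed against $g_y$. It is translation invariant on $\Lambda'$ because $r$ divides $L$.

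If $t\ge L^{3/2}$, then all harmonics and this polynomial are bounded by $\epsilon r^CL^3(tL^{-3/2})^3=\epsilon r^CL^{-3/2}t^3$, and we are done. Assume $t\le L^{3/2}$. The Taylor remainder then obeys the same bound, and it remains to treat $j\ne0$.

For $|j|>L^{1/10}$, replacing $\beta$ by $\beta'$ in the weight of the norm gains a factor smaller than $L^{-10}$.

For $0<|j|\le L^{1/10}$, choose $a$ with $j_a\neq0$, and sum along the progressions $x+nre_a$. By $\omega$-periodicity, the summand is $e^{-inrj_a\omega}$ times an amplitude. The amplitude depends on $n$ only through $g_y$, the local background and the local covariance. By (5.3), (5.5) and Lemma 5.2, its fourth difference in $n$ is smaller by a factor $r^CL^{-4}$.

Sum by parts four times and use (5.2). These harmonics contribute at most $\epsilon r^CL^3(L^{1/10}/L)^4=\epsilon r^CL^{-0.6}$. ∎

We now absorb the polynomial into the Gaussian part. Choose $\delta=\epsilon r^C$ large enough that $P_{2,y}+\delta\sum_{|y'-y|\le2d'}|\nabla f'_{y'}|^2\ge0$, and put
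$$Q'_y=Q_y^1+P_{2,y}+\delta\sum_{|y'-y|\le2d'}\big(|\nabla f'_{y'}|^2-|\nabla f'_y|^2\big).$$
This form satisfies (3.1) with constant $c'$, and $|\mathbb A'-\mathbb A|\le\epsilon r^C$.

Choose $\vartheta'$ so that the linear part of
$$Q_y^1(f'+L^{3/2}\vartheta)+P_{1,y}+P_{2,y}-Q'_y(f'+\vartheta')\tag{5.6}$$
vanishes on constant $\eta'$. Then $\vartheta'=L^{3/2}\vartheta+O(\epsilon L^3)$. Expression (5.6) is now a constant plus a term $\mathsf N_y$, which is a combination of differences of $\eta'$ and of $|\eta'|^2$ at different sites.

Define $\mathsf N_y$ for all $\psi$ by replacing $\eta'$ with zero at bad sites. Then $\sum_y\mathsf N_y=0$ identically. Define $S'$ from $Q'$ and $\vartheta'$, and set
$$u'_y=S_y^1-S'_y+\mathsf G_y+\mathsf R_y-\mathsf N_y-\mathrm{const},$$
where the constant is the sum of $P_0$ and the constant in (5.6).

If $t'_y\le p'$, then $u'_y=\mathsf G_y-P_0-P_{1,y}-P_{2,y}+\mathsf R_y$. By Lemma 5.3, this is at most $\epsilon'(1+t'_y)^3$, because $\epsilon'\ge\epsilon L^{-1/10}$. For arbitrary $\psi$, each of $S_y^1-S'_y$, $\mathsf G_y$, $\mathsf R_y$, $\mathsf N_y$ and the constant is at most $\epsilon L^{40}$. So $\|u'_y\|\le\epsilon'^{\,0.9}$. The ranges and the $\omega'$-periodicity follow from the construction.

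### 5.5 Marked weights

Let $o'$ consist of the cells that contain $o$. We repeat Sections 5.2 and 5.3, including $o'^*$ in the support of the marked object, and we make no further subtraction.

Fine marked sets other than $o^*$ have total weight $O(L^{-1})\|\mathsf M\|_*$. One that reaches $n\ge1$ coarse blocks outside $o'^*$ has at least $Ln/C$ additional fine blocks. Every additional object costs $\epsilon^{0.85}$, and the error in (3.3) is smaller still. Hence $\|\mathsf M'\|_*\le(1+L^{-1/2})\|\mathsf M\|_*$. Moreover, if $\mathsf b(o'^*)=0$,
$$\mathsf M'(o'^*,\psi)=\mathbb E\big[\mathsf M(o^*,\phi)\mathbf 1_{\mathsf b(o^*)=0}\big]+O(L^{-1/2}\|\mathsf M\|_*).\tag{5.7}$$
This completes the proof of Proposition 5.1. ∎

## 6. Smectic and columnar order

We now prove Theorem 2.3. Put $\beta_0=N$ and $\beta_{n+1}=\beta_nL_n$, and let $\ell_n=r_nL_0\cdots L_{n-1}$ be the side of a block at step $n$.

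### 6.1 Tuning the lattice

Since $\ell_{n+1}\ge L_n\ell_n$, a nested interval argument gives $\omega_*$ such that
$$\frac{\ell_n\omega_*}{2\pi}\in\sqrt2+[0,2/L_n]\pmod1\qquad\text{for all }n.$$
In particular, $\omega_*/2\pi$ is irrational.

Fix a final step $\bar n$, and take $\mathcal L=128\ell_{\bar n}$. Let $\omega$ be a point of $(2\pi/\mathcal L)\mathbb Z$ nearest to $\omega_*$. Then (5.2) holds at every step $n<\bar n$, because $\mathrm{dist}(j\sqrt2,\mathbb Z)\ge1/(4|j|)$. The changes in the stiffness are summable, so it stays between $C_0^{-1}$ and $C_0$.

Given matrices $|\vartheta_n|\le L_n^{-2}$ for $n<\bar n$, put $\vartheta_{\bar n}=0$. Start from Proposition 4.4 with $\vartheta_0$, and apply Proposition 5.1 repeatedly. After step $n$, replace the computed value $L_n^{3/2}\vartheta_n+\delta_n$ of $\vartheta'$ by $\vartheta_{n+1}$, keeping the other data.

The increments $\delta_n$ are continuous in $(\vartheta_0,\dots,\vartheta_n)$. Indeed, at each fixed field the data are finite sums of integrals to which dominated convergence applies. The fluctuation integrals have non-degenerate Gaussian densities, the boundaries of the cutoffs have measure zero, and the definition of bad sites does not involve $\vartheta$.

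The map $\vartheta_n\mapsto L_n^{-3/2}(\vartheta_{n+1}-\delta_n)$ sends the product of the balls into itself. By Brouwer's theorem it has a fixed point. At the fixed point no replacement occurs. So the gas on the corresponding torus gives an effective weight at every step, ending with $\vartheta_{\bar n}=0$.

### 6.2 Correlations on the torus

For a marked weight, the norms $\|\mathsf M_n\|_*$ are at most $2\|\mathsf M_0\|_*$. Let $F_n(\theta)$ be the value of $\mathsf M_n(o^*,\cdot)$ at the constant field $\theta$. The errors in this subsection are proportional to $\|\mathsf M_0\|_*$.

In (5.7), the field $\psi$ enters only through the mean of a Gaussian vector of dimension at most $r^C$, with covariance at least $c/C$. Comparing two such vectors in total variation gives, for $n\ge1$ and $\mathsf b(o^*)=0$,
$$|\mathsf M_n(o^*,\phi)-F_n(\theta)|\le CL_n^{-1/3}\Big(1+\sqrt{\beta_n}\max_{x\in(o^*)^+}\mathrm{dist}(\phi_x,\theta)\Big).\tag{6.1}$$
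Insert this in (5.7) at the next step, with $\psi\equiv\theta$, and use $\mathbb E\max|\xi_x|\le r^C$. We get $|F_{n+1}-F_n|\le CL_n^{-1/4}$. Hence
$$\sup_\theta|F_{\bar n}-F_n|\le CL_n^{-1/4}\qquad(1\le n\le\bar n).\tag{6.2}$$

At the last step the torus has side $128r$. Fields with $\max|\eta|>L^{1/10}$ have relative weight at most $\beta^{Cr^3}e^{-cL^{1/5}}$. On the other fields, $e^{-\sum u}\,\Xi[K]=1+O(\epsilon^{1/2})$, and the marked sum equals $\mathsf M(o^*)+O(L^{-1/2})$. The weight $e^{-\sum S}$ is invariant under constant shifts. By (6.1), the expectation of the inserted function is therefore
$$\int_{\mathbb T}F_{\bar n}(\theta)\,d\theta+O(L_{\bar n}^{-1/5}).\tag{6.3}$$

The construction has two further exact properties.

- If the two parts of $o^*$ do not touch at step $n$, the function $F_n$ of a product of two observables is the product of their functions $F_n$.
- Moving an observable by $\mathsf ay$, with $y\in\ell_n\mathbb Z^3$, replaces $F_n(\theta)$ by $F_n(\theta-\Omega y)$.

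### 6.3 The Bragg peaks

Here $o(1)$ denotes an error that tends to zero as $N\to\infty$, uniformly in $\bar n$ and in the positions.

Apply Proposition 4.4, (5.7) and (6.2) to $e^{i\phi_y^a}$. We find $F_{\bar n}(\theta)=e^{i\theta_a}+o(1)$. So $e^{i(\phi_y^a-\phi_0^a)}$ has expectation $1+o(1)$ for all distant $y$. In the same way, the probability that a given neighborhood of radius $5$ contains a bad site or a large cell is $o(1)$.

Given the particles, the component $\sigma_a$ of $\Phi(w)$ is Gaussian, with mean $1+2/A$ times that of $\Phi^0(w)$, and with variance $O(L^3/N)$. Consequently the component $\sigma_a$ of $\Phi^0(w)$ is $\bar\sigma_ae^{i\phi_y^a}+o(1)$ in probability, where $y$ is the cell of $w$.

Define the rows $\kappa_a$ of a matrix $\kappa$ by $(\kappa\mathsf a)_{ab}=q\,\mathsf a_{ab}-N^{-1/2}(\vartheta_0)_{ab}$. By (4.1), the marks satisfy $\theta_i=\kappa x_i+O(N^{-1/2})$. Consider the linear statistic
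$$\hat\rho_a=N^{-1}\sum_ig(x_i)\,e^{iq(x_i)_a}.$$
Its fourth moment is bounded uniformly in $N$. Thus $\tau_x\hat\rho_a=\bar\sigma_ae^{i\phi_y^a-i\kappa_a\cdot x}+o(1)$ in $L^2$, where $y$ is the cell of $x$.

Now let $\bar n\to\infty$ along an ultrafilter. The torus measures converge to a translation-invariant Gibbs state $\mu$. The parameters $\mathsf a$ and $\kappa$ converge, and $\omega\to\omega_*$. For all large $x\in\mathbb R^3$,
$$\mu\big(\overline{\hat\rho_a}\ \tau_x\hat\rho_a\big)=\big(\bar\sigma_a^2+o(1)\big)\,e^{-i\kappa_a\cdot x}.\tag{6.4}$$
Averaging against $e^{i\kappa_a\cdot x}$ shows that $\hat\rho_a$ has a non-zero component along an eigenfunction $f_a\in L^2(\mu)$ with $\tau_xf_a=e^{-i\kappa_a\cdot x}f_a$. Note that $\kappa_a=qe_a+O(N^{-1/2})$, so the $\kappa_a$ are linearly independent. Also, $\kappa\mathsf ay\equiv\Omega y$ modulo $2\pi$ for $y\in\mathbb Z^3$.

### 6.4 Absence of any other order

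By (6.1) and (6.2), the functions $F_{\bar n}$ of an observable $O$ converge uniformly to a continuous function $F^O$. Write $O_y=\tau_{\mathsf ay}O$ for $y\in\mathbb Z^3$. The uniform $L^2$-continuity of translations lets us pass to the limit in $\mathsf a$. From (6.2), (6.3) and the two exact properties we obtain
$$\mu(\overline O\,O'_y)-\int\overline{F^O}\,F^{O'_y}\,d\theta\to0\qquad\text{as }|y|\to\infty,\tag{6.5}$$
and
$$\sup_{y\in\mathbb Z^3}\ \sup_{y'\in\ell_n\mathbb Z^3}\big\|F^{O'_{y+y'}}-F^{O'_y}(\cdot-\Omega y')\big\|_\infty\to0\qquad\text{as }n\to\infty.\tag{6.6}$$

Let $\hat F_j$ denote Fourier coefficients in $\theta$. By (6.6), $\hat F_j^{O'_y}$ equals $e^{-ij\cdot\Omega y}$ times a uniform limit of periodic functions of $y$. By (6.5), every correlation function of the $\mathbb Z^3$-action is therefore an almost periodic function plus a function that tends to zero. It follows that the correlations of the continuous spectral part tend to zero. It also follows that each eigenvalue is $y\mapsto e^{-ij\cdot\Omega y}$ times a periodic character. The index $j$ is unique, since $\omega_*/2\pi$ is irrational.

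Let $\Pi$ be the projection onto an eigenspace with index $j$. Averaging (6.5) shows that
$$\langle O,\Pi O'\rangle=\overline{\hat F_j^O}\cdot(\text{a number that does not depend on }O).$$
So all eigenfunctions with index $j$ are proportional to one another. Each index thus carries at most one eigenvalue, and that eigenvalue is simple. In particular the action is ergodic, and we may take $|f_a|=1$. The product $\prod_af_a^{j_a}$ has index $j$, so these products span the whole point spectrum.

Let $\Theta\in\mathbb T$ be the vector of the arguments of the $f_a$. It is measurable at infinity, since each $f_a$ is a limit of spatial averages. Translations act on it by $\Theta\mapsto\Theta-\kappa x$, which is a transitive action on $\mathbb T$. Hence $\Theta$ is uniformly distributed, and the conditional measures $\mu_\theta=\mu(\,\cdot\,|\,\Theta=\theta)$ can be chosen to be Gibbs states that are translates of one another.

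Each $\mu_\theta$ is invariant under the translations with $\kappa x\in2\pi\mathbb Z^m$. By (6.4), its density has a non-zero Fourier coefficient at every $\kappa_a$. So it is invariant under no other translation.

Finally, $O'-\mu(O'|\Theta)$ lies in the continuous spectral subspace, so its lattice translates tend weakly to zero. The same holds for all translates, because the translates over one cell form a compact subset of $L^2(\mu)$. Testing against $O\,\varphi(\Theta)$ gives, for every bounded $\varphi$,
$$\int\varphi(\theta)\,\big[\mu_\theta(O\,\tau_xO')-\mu_\theta(O)\,\mu_\theta(\tau_xO')\big]\,d\theta\to0\qquad\text{as }|x|\to\infty.$$
Changing $\theta$ slightly amounts to translating both observables slightly. So the bracket is continuous in $\theta$, uniformly in $x$, and it tends to zero for every $\theta$.

Thus $\mu_\theta$ is an $m$-periodic liquid. This proves Theorem 2.3 and, by Lemma 4.5, Theorem 2.2. ∎
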